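\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=25mm,right=25mm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cyc}{\sum_{\rm cyc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Generic Nondegeneracy in the Planar Five-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Planar central configurations are the critical points of the Newtonian potential on the space of shapes. A problem going back to Smale asks whether this potential is a Morse function for almost all masses. The answer was known for at most four bodies. We prove that it is affirmative for five bodies: outside an algebraic hypersurface in the space of masses, every planar central configuration is nondegenerate. The proof eliminates the masses and computes a Jacobian in a limit where four bodies become collinear.
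\end{abstract}

\section{Introduction}

A {\it central configuration} of $n$ positive masses $m_i$ is a tuple of distinct points $q_i\in\mathbb{R}^2$ such that, for some $\lambda$,
\begin{equation}\label{eq:cc}
\sum_{j\neq i}m_j\,(r_{ij}^{-3}-\lambda)(q_i-q_j)=0\qquad(i=1,\dots,n),
\end{equation}
where $r_{ij}=|q_i-q_j|$. These are the shapes of the rigidly rotating solutions of the $n$-body problem. Set $U=\sum_{i<j}m_im_j/r_{ij}$ and $I=\sum_{i<j}m_im_jr_{ij}^2$. Then $\lambda=U/I$, and the central configurations are the critical points of $U\sqrt I$ on the {\it shape space} of configurations modulo orientation-preserving similarities. A central configuration is {\it nondegenerate} if the Hessian on the shape space is nonsingular.

Smale \cite{Sm70,Sm71} proposed to count central configurations by Morse theory. Degenerate ones exist for special masses when $n\geq4$ \cite{Pal}, so the problem is whether $U\sqrt I$ is a Morse function for almost all masses. Palmore \cite{Pal} announced a positive answer without proof. Moeckel \cite{Moe} proved it for $n=4$ in 1985, and Yu \cite{Yu} records it as a conjecture that is open for $n\geq5$. Some regions of the mass space are understood, such as widely separated masses \cite{Xia} and equal masses for $n\leq7$ \cite{MZ}.

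Much more is known about finiteness, which is a weaker property. Hampton and Moeckel \cite{HM} proved it for four bodies. Albouy and Kaloshin \cite{AK} proved it for five bodies with generic masses, and Jensen and Leykin \cite{JL} gave a tropical proof. Recent preprints treat five arbitrary positive masses \cite{CT,LL5,To} and generic masses for every $n$ \cite{LL}. These results do not exclude an isolated multiple solution of \eqref{eq:cc} that persists on an open set of masses. Sard's theorem does not exclude it either, because the set of solutions $(q,m)$ is not known to be cut out transversally. Our main result rules it out for five bodies.

\begin{theorem}\label{thm:main}
There is a nonzero homogeneous polynomial $H(m_1,\dots,m_5)$ such that, for all positive masses with $H(m)\neq0$, every central configuration of the planar five-body problem is nondegenerate.
\end{theorem}

In particular, Palmore's lower bound \cite{Pal}, which assumes nondegeneracy, applies to generic masses.

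\begin{corollary}\label{cor:count}
If $H(m)\neq0$, there are at least $132$ planar central configurations of five bodies up to orientation-preserving similarity.
\end{corollary}

Like the finiteness proofs, ours uses complex solutions and valuations. The difference is that we prescribe the valuation on the positions of four bodies, so that only the fifth body has to be located. We first show that the shape determines the masses on a hypothetical degenerate family, and that the family projects onto an open set of shapes of four of the bodies. We then flatten these four bodies onto a line in a generic way. Only two kinds of limit can occur. In both, the mass-free equations of Williams \cite{Wi} and the pentad of factor analysis \cite{DSS} have a Jacobian of the required rank.

The first step uses the equality between the number of mass ratios of five bodies and the dimension of the shape space of four bodies. The problem for $n\geq6$ remains open. We do not compute $H$.

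\medskip\noindent
{\bf Structure of the paper.}
In \S\ref{sec:eq}, we reduce Theorem \ref{thm:main} to a bound on tangent spaces and derive the mass-free equations. In \S\ref{sec:line}, we study these equations when four bodies are generic points of a line. In \S\ref{sec:proj}, we construct the projection to four bodies. The theorem and its corollary are proved in \S\ref{sec:proof}.

\section{The scheme of central configurations}\label{sec:eq}

We write $q_i=(x_i,y_i)$, $z_i=x_i+\sqrt{-1}\,y_i$, $w_i=x_i-\sqrt{-1}\,y_i$ and $x_{ij}=x_i-x_j$, and similarly for other differences. A complex configuration includes a choice of $r_{ij}=r_{ji}\neq0$ with $r_{ij}^2=z_{ij}w_{ij}$. We set
$$
\rho_{ij}=r_{ij}^{-3},\qquad t_{ij}=\rho_{ij}-\lambda,\qquad \Delta_{ijl}=\det(q_i-q_l,\,q_j-q_l).
$$
The symbol $\cyc$ denotes a sum over the cyclic permutations $(a,b,c)$ of $(1,2,3)$. The symbol $\det(1,u_a,v_a)$ denotes the determinant with rows $(1,u_a,v_a)$, $a=1,2,3$.

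The {\it stress matrix} is the symmetric matrix with off-diagonal entries $m_im_jt_{ij}$ and zero row sums. By \eqref{eq:cc}, it annihilates $(1)_i$, $(x_i)_i$ and $(y_i)_i$. We use the following results on positive masses.
\begin{itemize}
\item[(R1)] There are $n!/2$ collinear central configurations. They are nondegenerate of index $n-2$ \cite{Sm70,Pac}.
\item[(R2)] The number of planar central configurations is finite for $n\leq4$ (Euler, Lagrange, \cite{HM}). For $n=5$ it is finite outside a proper algebraic set of masses \cite{AK}.
\item[(R3)] The stress matrix of a noncollinear planar central configuration of five bodies never has rank one \cite{AF}.
\end{itemize}

A {\it valuation} is a non-archimedean absolute value that is trivial on $\C$. We extend valuations to field extensions without comment. An element $u$ is {\it bounded} if $|u|\leq1$, in which case $\bar u$ is its residue. It is a {\it unit} if $|u|=1$.

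\subsection{A degenerate component}

Let $\cX$ be the smooth six-dimensional variety of complex configurations of five points modulo similarities. We may normalize $q_1=(0,0)$, $q_2=(1,0)$ and $r_{12}=1$. Let $\cS$ be the scheme of triples $(q,\lambda,m)$ defined by \eqref{eq:cc} and $\sum m_i=1$, with $q\in\cX$. Zero masses are allowed. Let $\cS_+$ be the set of its real points with all $r_{ij}$ and $m_i$ positive.

We assume that Theorem \ref{thm:main} is false and derive a contradiction. The masses that admit a degenerate central configuration form a semialgebraic set, which must then have interior points. By (R2) and semialgebraic triviality, there is a connected Nash manifold $\Sigma$ such that:
\begin{itemize}
\item $\Sigma$ is open in $\cS_+$ and projects diffeomorphically onto an open set of masses;
\item every point of $\Sigma$ is a degenerate central configuration.
\end{itemize}
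We shrink $\Sigma$ freely. Its Zariski closure $V\subset\cS$ is irreducible of dimension four. A kernel vector of the Hessian gives a nonzero tangent vector of $\cS$ along which the masses are stationary. This vector is not tangent to $\Sigma$. By semicontinuity,
\begin{equation}\label{eq:tangent}
\dim T_p\cS\geq5\qquad\text{for every }p\in V.
\end{equation}

No four bodies are collinear at a point of $\Sigma$. Indeed, by (R1) the remaining body, say body $5$, would lie off their line. The normal components of \eqref{eq:cc} would give $t_{i5}=0$ for $i\leq4$, so four collinear points would be equidistant from $q_5$.

\subsection{Elimination of the masses}

Set $A_a=t_{bc}t_{a4}$ and
\begin{align}
W_5&=\cyc A_a\,\Delta_{bc5}\Delta_{a45},\label{eq:W}\\
\Pi&=\det(1,\ A_a,\ t_{bc}t_{a5}t_{45}+t_{a4}t_{b5}t_{c5}).\label{eq:Pi}
\end{align}
For $l\leq4$, define $W_l$ by exchanging $l$ and $5$ in $W_5$. Expanding \eqref{eq:Pi} shows that $\Pi$ is the {\it pentad}
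$$
\Pi=\frac1{10}\sum_{\pi\in S_5}{\rm sgn}(\pi)\,\pi(t_{12}t_{23}t_{34}t_{45}t_{51}).
$$

\begin{lemma}\label{lem:equations}
In the variable $\lambda$, each $W_l$ has degree at most one and $\Pi$ has degree at most two. They all vanish on the open subscheme of $\cS$ where the masses are nonzero and the configuration is noncollinear.
\end{lemma}

\begin{proof}
The coefficient of $\lambda^2$ in $W_5$ is $\cyc\Delta_{bc5}\Delta_{a45}=0$. The coefficients of $\lambda^3,\lambda^4,\lambda^5$ in $\Pi$ are antisymmetrizations of products of at most two distinct $\rho_{ij}$. Each such product is fixed by a transposition, so these coefficients vanish.

Take the determinant of the $i$-th equation \eqref{eq:cc} with $q_i-q_5$. This shows that the skew-symmetric matrix $(t_{ij}\Delta_{ij5})_{i,j\leq4}$ annihilates $(m_1,\dots,m_4)$. Hence its Pfaffian $W_5$ vanishes, and likewise every $W_l$.

Locally, the stress matrix factors through a free module $G$ of rank two. Thus $m_im_jt_{ij}=\beta(g_i,g_j)$ for a symmetric form $\beta$ on $G$. The pentad of these quantities is an alternating multilinear function of the five elements $g_i^2$ of ${\rm Sym}^2G$, which has rank three. It is therefore zero. It also equals $\Pi\prod m_i^2$.
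\end{proof}

\subsection{Two estimates}

\begin{lemma}\label{lem:pair}
Over a valued field, suppose that $W_1=W_2=W_3=0$, where the determinants $\Delta$ are formed from bounded points $p_1,\dots,p_5$. Assume the following.
\begin{enumerate}
\item $\Delta_{123}$ and all $r_{ij}$ other than $r_{45}$ are units, and $|r_{45}|\leq\|p_4-p_5\|$.
\item For distinct $a,b\leq3$, one of $\Delta_{ab4},\Delta_{ab5}$ is a unit.
\item Either $\lambda=0$, or $\bar\rho_{12},\bar\rho_{13},\bar\rho_{23}$ are distinct.
\end{enumerate}
Then $|r_{45}|\geq1$.
\end{lemma}

\begin{proof}
Put $N=\max(1,|\lambda|)$. After the $\lambda^2$ terms cancel, $W_a$ is the sum of $\pm\rho_{45}t_{bc}\Delta_{123}\Delta_{45a}$ and terms of absolute value at most $N$. By (3), $|t_{bc}|=N$ for at least two indices $a$. For these, $\rho_{45}\Delta_{45a}$ is bounded. By (2), the vector $\rho_{45}(p_4-p_5)$ is bounded. Hence $|r_{45}|^{-2}\leq1$.
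\end{proof}

\begin{lemma}\label{lem:test}
Over a valued field, let $q_j$ be bounded points whose mutual distances are units. Assume $|m_j|\leq1$ and $|\lambda|=1$. Let $q=(z,w)$, at distances $r_j$ from the $q_j$, satisfy
\begin{equation}\label{eq:test}
\lambda q=\sum_jm_jr_j^{-3}(q-q_j).
\end{equation}
\begin{enumerate}
\item If $m_i$ and $z_i$ are units, then $|z-z_i|\geq1$. The same holds for $w$.
\item If all $z_j$ and $w_j$ are units, then $q$ is bounded.
\end{enumerate}
\end{lemma}

Equation \eqref{eq:test} is \eqref{eq:cc} for a massless body, when the total mass is one and the center of mass is the origin.

\begin{proof}
Put $\alpha_j=|z-z_j|$ and $\beta_j=|w-w_j|$. The $j$-th terms of the $z$-equation and the $w$-equation have absolute values
$$
F_j=|m_j|\alpha_j^{-1/2}\beta_j^{-3/2},\qquad G_j=|m_j|\alpha_j^{-3/2}\beta_j^{-1/2}.
$$
At most one $\alpha_j$ and at most one $\beta_j$ is less than one.

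(1) Suppose $\alpha_i<1$. Then $|z|=1$, and $\alpha_j=1$ for $j\neq i$. If $|w|>1$, the $z$-equation forces $F_i=1$. Then $G_i=|w|^4$ is the unique largest term of the $w$-equation, which is impossible. If $|w|\leq1$, then $G_i>1$, so $G_j\geq G_i$ for some $j\neq i$. This gives $\beta_j<1$ and $\beta_i=1$. Now $F_j>G_j\geq G_i>F_i>1$, so $F_j$ is the unique largest term of the $z$-equation. This is again impossible.

(2) Suppose $|z|>1$. The $z$-equation gives an index $j$ with $\beta_j<1$ and $F_j=|z|$. Then $|w|=1$, whereas $G_j=\beta_j<1$ and all other $G_i$ are less than one. This contradicts the $w$-equation. The case $|w|>1$ is symmetric.
\end{proof}

Part (1) recovers the fact that a massless body has only finitely many equilibria relative to a real central configuration of at least two positive masses (see \cite{HJ}). Otherwise there is a real curve of equilibria, and $z$ is nonconstant on it. Its function field has a valuation with $|z-z_i|<1$, where $q_i$ is any body off the center of mass.

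\section{Four generic points on a line}\label{sec:line}

In this section $q_i=(x_i,0)$ for $i\leq4$, where $x_1=0$, $x_2=1$, and $x_3,x_4$ are algebraically independent. We write $k$ for the algebraic closure of $\C(x_3,x_4)$. We have $\rho_{ij}=\pm x_{ij}^{-3}$, with arbitrary fixed signs. All statements are invariant under relabelling, under affine changes of $x$ with the corresponding rescaling of $\rho$ and $\lambda$, and under a simultaneous change of sign of $\rho$ and $\lambda$.

\subsection{A special quadruple}

Draw an arrow $i\to j$ when $\rho_{ij}=x_{ij}^{-3}$. This tournament on four vertices contains a transitive triple. Call the middle vertex of the triple $1$, and the vertex outside it $2$. After a change of sign and a suitable naming of the other two vertices, we have $2\to1$, $3\to1$, $1\to4$ and $3\to4$. Let $\omega=e^{2\pi\sqrt{-1}/3}$. At the quadruple
\begin{equation}\label{eq:special}
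(x_1,x_2,x_3,x_4)=(0,1,\omega,-1)
\end{equation}
we have $\rho_{12}=\rho_{13}=\rho_{14}=1$ and $\rho_{34}=-1$. The complex moduli of $\rho_{23}$ and $\rho_{24}$ are $3^{-3/2}$ and $1/8$. The {\it special valuation} of $k$ is an extension of the order of vanishing at \eqref{eq:special}. Whenever we use it, we adopt this labelling.

We set
$$
R=\det(1,\ \rho_{bc}\rho_{a4},\ \rho_{bc}+\rho_{a4}),\qquad P(\lambda)=\cyc A_a\,x_{bc}x_{a4}.
$$
If $A_1=A_2=A_3$ for some $\lambda$, then $R=0$. The polynomial $P$ is the Pfaffian of $(t_{ij}x_{ij})_{i,j\leq4}$, and it has degree at most one. We regard $\Pi$ as a quadratic form $\Pi_\lambda(f)$ in $f=(t_{15},\dots,t_{45})$. By \eqref{eq:Pi},
\begin{equation}\label{eq:ones}
\Pi_\lambda(1,1,1,1)=R.
\end{equation}

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item For any distinct $x_1,x_2,x_3$, the function $R$ of $x_4$ is nonzero unless $\rho_{12}=\rho_{13}=\rho_{23}$. In particular, $R\neq0$ in $k$.
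\item $P$ has degree one. Its root $\lambda_0$ differs from $0$ and from every $\rho_{ij}$. It has residue $1$ for the special valuation.
\item For $\lambda\in\{0,\lambda_0\}$, no nonzero vector $f$ satisfies $t_{jl}f_i=t_{il}f_j$ for all distinct $i,j,l\leq4$.
\item No point $q_5$, over any extension of $k$, has $\rho_{15}=\rho_{25}=\rho_{35}=\rho_{45}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $x_4\to\infty$, we have $R=\cyc\rho_{bc}(\rho_{ca}-\rho_{ab})\rho_{a4}+O(x_4^{-6})$. By the Vandermonde determinant, no nontrivial combination of the three functions $(x_4-x_a)^{-3}$ is $O(x_4^{-6})$.

(2) At \eqref{eq:special},
$$
P=(1-\lambda)(\rho_{23}x_{23}x_{14}+\rho_{24}x_{24}x_{31}+\rho_{34}x_{34}x_{12}).
$$
The three summands have moduli $1/3$, $1/4$ and $1$, so their sum is nonzero. This gives the degree and the residue. The pole of $P$ at $x_4=x_a$ shows that $\lambda_0\to\rho_{bc}$ as $x_4\to x_a$. Hence $\lambda_0$ depends on $x_4$, so it is neither $0$ nor $\rho_{bc}$. The other pairs follow by symmetry.

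(3) All $t_{ij}$ are nonzero, so all $f_i$ would be nonzero. Then $t_{ij}/(f_if_j)$ would be independent of the pair. This gives $A_1=A_2=A_3$, contrary to (1).

(4) The monic quadratic $(x-z_5)(x-w_5)$ would take values $s\omega_i$ at the $x_i$, with $s\neq0$ and $\omega_i^3=1$. Its third divided difference gives $\sum_i\omega_i/\prod_{j\neq i}x_{ij}=0$. Since $x$ is generic, the poles along $x_i=x_j$ force all $\omega_i$ to be equal. But a monic quadratic cannot take one value four times.
\end{proof}

\subsection{A fifth point in the plane}

In this subsection $\lambda=\lambda_0$. The vector $(x_{bc}x_{a4})_a$ is orthogonal to $(1,1,1)$ and to the nonconstant vector $(A_a)_a$. Thus $A_c-A_b=\kappa x_{bc}x_{a4}$ with $\kappa\neq0$, and $\Pi_{\lambda_0}=\kappa Q$, where
\begin{equation}\label{eq:Q}
Q(f)=f_4L+M,\qquad L=\cyc\ell_af_a,\quad \ell_a=t_{bc}x_{bc}x_{a4},\quad M=\cyc t_{a4}x_{bc}x_{a4}f_bf_c.
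\end{equation}
All six coefficients of $Q$ are nonzero. Moreover,
\begin{equation}\label{eq:sum}
\ell_1+\ell_2+\ell_3=\cyc\rho_{bc}x_{bc}x_{a4}\neq0,
\end{equation}
because this function has a pole along $x_b=x_c$.

\begin{proposition}\label{prop:curve}
Regard $Q$ as a function of $q_5=(z,w)$ through $f_i=\rho_{i5}-\lambda_0$. At any zero of $Q$ that is not defined over $k$, one has $dQ\neq0$ and $z\neq w$.
\end{proposition}

\begin{proof}
We first claim that $L$ and
$$
\partial_wL=-\frac32\sum_{a=1}^3\frac{\ell_a\rho_{a5}}{w-x_a}
$$
have no common zero with $z=x_4$ and $w\neq x_1,x_2,x_3$. Use the special valuation. Then $\ell_1$ is a unit, $\bar\ell_2=\bar\ell_3=0$ and $\bar\lambda_0=1$.

If $|w|>1$ or $\bar w=\bar x_1$, the first term of $L$ dominates. If $w$ is bounded and $\bar w\neq\bar x_1,\bar x_2,\bar x_3$, the first term of $\partial_wL$ dominates. Finally, let $\bar w=\bar x_a$ with $a=2$ or $3$. Then $\bar\rho_{15}^{\,2}=(-\bar x_a)^{-3}=-1$, so $f_1$ is a unit. Now $L=0$ forces $|\ell_a\rho_{a5}|=1$, and the $a$-th term of $\partial_wL$ dominates. This proves the claim.

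Consider a zero of $Q$ as in the statement. By symmetry, we may assume that $z$ is transcendental over $k$. Choose a new valuation, trivial on $k$, such that $\zeta=z-x_4$ has $|\zeta|<1$.

Suppose $|w|>1$. Then $\bar f_a=-\lambda_0$ for $a\leq3$, so $L$ is a unit by \eqref{eq:sum}, and $f_4=-M/L$ is bounded. In $\partial_zQ$, the term $L\,\partial_z\rho_{45}$ has absolute value $|\zeta|^{-5/2}|w|^{-3/2}$. All other terms have absolute value at most $|w|^{-3/2}$. Hence $\partial_zQ\neq0$, and clearly $z\neq w$.

Suppose $w$ is bounded. Then $|f_4|>1$. If $\bar w=x_a$ with $a\leq3$, the term $f_4f_a$ dominates $Q$, which is impossible. So $f_1,f_2,f_3$ are bounded, and $L=-M/f_4$ has residue zero. By the claim, $\partial_wL$ is a unit. On the other hand,
$$
|\partial_w(1/f_4)|=|\zeta|^{3/2}|w-x_4|^{1/2}<1.
$$
Therefore $\partial_w(Q/f_4)$ is a unit, and $dQ\neq0$. If $z=w$, the derivative of $L$ along the diagonal is the unit $2\partial_wL$, so $|L|=|\zeta|$. This contradicts $|M/f_4|\leq|\zeta|^3$.
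\end{proof}

\subsection{A fifth point on the line}

Let $x_5\neq x_1,\dots,x_4$ lie in an extension of $k$, and let $\rho_{i5}=\pm x_{i5}^{-3}$.

\begin{lemma}\label{lem:five}
\begin{enumerate}
\item The five principal $4\times4$ Pfaffians of $B=(t_{ij}x_{ij})_{i,j\leq5}$ have no common root $\lambda$.
\item If $x_5$ is transcendental over $k$, then $\Pi$ has degree two in $\lambda$ and its roots are simple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A common root must be $\lambda_0$. For the special valuation, $B_{12},B_{13}$ have residue zero, and $B_{23},B_{24},B_{34}$ are units. Two of the equations are
$$
B_{12}B_{35}-B_{13}B_{25}+B_{23}B_{15}=0,\qquad B_{23}B_{45}-B_{24}B_{35}+B_{34}B_{25}=0.
$$
The first shows that $x_5$ is bounded and $\bar x_5\neq0$. The second shows that $\bar x_5\neq1,\omega,-1$. The first then gives $\bar B_{15}=0$, so $\bar x_5\in\{-\omega,-\omega^2,\omega^2\}$.

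The residue of the second equation is an identity in $\mathbb{Q}(\omega)$, with $\bar B_{ij}=\pm\bar x_{ij}^{-2}-\bar x_{ij}$. If $\bar x_5=-\omega$ or $-\omega^2$, then $\bar x_{23}$ and $\bar x_{45}$ have norm $3$, and the other four differences are prime to $3$. So the first term is the only one that is not integral at $3$. If $\bar x_5=\omega^2$, then $\bar B_{24}=\pm\frac14-2$ and $\bar B_{35}$ has norm $28/9$. So the second term is the only one that is not integral at $2$. Both cases are impossible.

(2) By \eqref{eq:ones}, the coefficient of $\lambda^2$ tends to $R\neq0$ as $x_5\to\infty$. To see that the discriminant is nonzero, specialize to \eqref{eq:special} and keep $x_5$ variable. Then $(A_1,A_2,A_3)=(1-\lambda)(t_{23},t_{24},t_{34})$. The value of $\Pi/(1-\lambda)$ at $\lambda=1$ is
$$
t_{15}\bigl(t_{23}(t_{34}-t_{24})t_{45}+t_{24}(t_{23}-t_{34})t_{35}+t_{34}(t_{24}-t_{23})t_{25}\bigr).
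$$
The second factor has a pole at $x_5=x_4$. Hence this value is nonzero, and $\lambda=1$ is a simple root.
\end{proof}

We keep these $\rho_{ij}$, but now form the determinants $\Delta$ from points $(x_i,y_i)$ with indeterminate $y=(y_1,\dots,y_5)$. They are linear forms on the plane $\PP^2$ of vectors $y$ modulo $(1)_i$ and $(x_i)_i$. The coordinate vectors give five points $e_1,\dots,e_5\in\PP^2$, no three of which are collinear. Let $\Gamma$ be the conic through them.

Each $W_l$ belongs to the pencil of conics through the four points $e_j$ with $j\neq l$. Let $R_l$ be the determinant $R$ of the corresponding four bodies. The only linear relation among the three products $\Delta\Delta$ in $W_l$ is that their sum is zero. So if $R_l\neq0$, then $\lambda\mapsto W_l$ is an isomorphism from $\PP^1$ onto the pencil. At $\lambda=\infty$, we interpret $W_l$ and $\Pi$ as their coefficients of $\lambda$ and $\lambda^2$.

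\begin{proposition}\label{prop:collinear}
Let $(x_5,y,\lambda)$, with $y\in\PP^2$ and $\lambda\in\PP^1$, be a solution of $W_1=\dots=W_5=\Pi=0$ over a field of transcendence degree one over $k$. Assume that $y$ is not defined over $k$. Then $\lambda$ is finite, and the Jacobian of these equations with respect to $(\lambda,y)$ has rank three.
\end{proposition}

\begin{proof}
First, $y\notin\Gamma$. Otherwise each $W_l$ vanishes at five points of $\Gamma$, hence also at $e_l$. The values $W_l(e_l)$ are the five Pfaffians, up to sign. This contradicts Lemma \ref{lem:five}(1), or Lemma \ref{lem:generic}(2) if $\lambda=\infty$.

Next we show that $x_5\notin k$. Suppose $x_5\in k$, and let $D\subset\PP^2$ be the irreducible curve over $k$ with generic point $y$.

\smallskip\noindent
\underline{Case $\lambda\in\PP^1(k)$.}
The curve $D\neq\Gamma$ is a component of the nonzero conic $W_5$, and it lies on every $W_l$. If $D$ is a conic, it misses $e_5$, so $W_1,\dots,W_4$ vanish identically. Otherwise we may assume that $D$ is the line $e_3e_4$. Then $W_3$ and $W_4$ vanish on $D$ and at $e_1,e_2,e_5$, hence identically.

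In both cases $R_3=R_4=0$. By Lemma \ref{lem:generic}(1), $x_5$ is algebraic over $\C(x_3)$ and over $\C(x_4)$, so $x_5\in\C$. Then $R_4$ vanishes identically in $x_3$, and the same lemma gives $\rho_{12}=\rho_{15}=\rho_{25}$. The identical vanishing of $W_4$ requires $t_{23}t_{15}-t_{13}t_{25}=(\rho_{23}-\rho_{13})t_{12}$ to vanish. Thus $\lambda=\rho_{12}$.

If $D$ is a conic, the same argument gives $\lambda=\rho_{13}$, which is absurd. If $D$ is the line $e_3e_4=\{\Delta_{125}=0\}$, the vanishing of $W_5$ on it gives $t_{23}t_{14}=t_{13}t_{24}$. At $\lambda=\rho_{12}$ this is false, because only the left side has a pole at $x_4=x_1$.

\smallskip\noindent
\underline{Case $\lambda\notin\PP^1(k)$.}
Suppose all $R_l\neq0$. Solving $W_l=0$ for $\lambda$ gives a rational function $\theta_l$ on $\PP^2$ that defines the $l$-th pencil. All $\theta_l$ restrict to the same nonconstant function on $D$. Its degree is
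$$
2\deg D-\sum_{j\neq l}{\rm mult}_{e_j}D
$$
for every $l$. So the five multiplicities are equal, and the degree is even. However, $(\theta_4,\theta_5):\PP^2\dashrightarrow\PP^1\times\PP^1$ is birational, since the two pencils share three base points. It does not contract $D$, so it maps $D$ birationally onto the diagonal. The degree is then one, which is a contradiction.

We may therefore assume $R_4=0$. Then $x_5$ is algebraic over $\C(x_3)$, and $\Pi$ vanishes identically in $x_4$ and $\lambda$. Use \eqref{eq:Pi} with $4$ and $5$ exchanged, and put $A'_a=t_{bc}t_{a5}$. The coefficient of $t_{45}$ is $\cyc t_{bc}(A'_c-A'_b)t_{a4}$. It must vanish to order three at $x_4=x_5$. The Wronskian of $t_{14},t_{24},t_{34}$ at this point is a nonzero polynomial in $\lambda$, because at $\lambda=0$ it is a nonzero multiple of a Vandermonde determinant. Hence $A'_1=A'_2=A'_3$. This quadratic polynomial in $\lambda$ has the three distinct roots $\rho_{12},\rho_{13},\rho_{23}$, which is absurd.

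\smallskip
Thus $x_5$ is transcendental over $k$, and all $R_l$ are nonzero. By Lemma \ref{lem:five}(2), $\lambda$ is finite and $\partial_\lambda\Pi\neq0$. Since $\Pi$ does not involve $y$, it remains to find two conics $W_l$ that are transversal at $y$.

The five conics are nonzero. They are distinct, because none of them is $\Gamma$. Any two meet at $y$ and at three of the $e_j$. By B\'ezout's theorem, they are transversal at $y$ unless they share a line. So we may assume that all five are pairs of lines. Then, for each $l$, the point $y$ lies on a line $e_ie_j$ with $i,j\neq l$. After relabelling, $y=e_1e_2\cap e_3e_4$. In this case $W_1=e_3e_4\cup e_2e_5$ and $W_3=e_1e_2\cup e_4e_5$ are transversal at $y$.
\end{proof}

\section{Projection to the shapes of four bodies}\label{sec:proj}

For fixed $q$, the equations of $\cS$ are equivalent to
$$
\sum_jm_j\rho_{ij}(q_i-q_j)=\lambda q_i+v,\qquad\sum_jm_j=1,
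$$
since these imply $v=-\lambda\sum m_jq_j$. They are linear in $(m,\lambda,v)$. Hence the scheme-theoretic fiber $F_q$ of $\cS\to\cX$ is an affine space.

\subsection{The shape determines the masses}

\begin{proposition}\label{prop:masses}
At a general point of $\Sigma$, the fiber $F_q$ is a point.
\end{proposition}

The proof uses a lemma on Lagrange's solution. Let $q_1,q_2,q_3$ be an equilateral triangle with $r_{ab}=\lambda=1$. Let $\mathcal Z$ be the surface of points $q_4$ together with their distances $r_{a4}\neq0$. It is irreducible, because the three functions $r_{a4}^2$ are independent modulo squares. A point of $\mathcal Z$ is an {\it equilibrium} for $(m_1,m_2,m_3)$ if $\sum_am_at_{a4}(q_4-q_a)=0$. For general $q_4$, this determines the masses:
$$
(m_1:m_2:m_3)=\mu(q_4):=(\Delta_{bc4}/t_{a4})_{a=1,2,3}.
$$

\begin{lemma}\label{lem:lagrange}
\begin{enumerate}
\item No point of $\mathcal Z$ has $t_{14}=t_{24}=t_{34}=0$.
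\item The map $\mu:\mathcal Z\dashrightarrow\PP^2$ is dominant. For generic masses, every equilibrium is nondegenerate.
\item For generic $q_4$, both $z_4$ and $w_4$ differ from the corresponding coordinates of the center of the masses $\mu(q_4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The numbers $s_a=r_{a4}^2$ satisfy $3(1+\sum s_a^2)=(1+\sum s_a)^2$. For cube roots of unity this fails modulo $1-\omega$.

(2) Equilibria are the critical points of $\sum m_a(2/r_{a4}+r_{a4}^2)$. For equal masses, the Hessian at the centroid is scalar by symmetry, and it has positive trace. So $\mu$ is dominant.

Where the vectors $t_{a4}(q_4-q_a)$ span the plane, the scheme of pairs $(q_4,m)$ is the graph of $\mu$. This graph is \'etale over generic masses. At any other point, either two of the $t_{a4}$ vanish, or $t_{a4}=0$ and $q_4$ lies on the line $q_bq_c$. There are finitely many such points. By (1), each is an equilibrium only for a line of masses.

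(3) Otherwise the equality would hold identically on $\mathcal Z$, so a general real $q_4$ would be the center of mass. Its barycentric coordinates are proportional to $\Delta_{bc4}$. This would force $t_{14}=t_{24}=t_{34}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:masses}]
Suppose that $\dim F_q=d\geq1$ on $\Sigma$. Since $\Sigma$ is open in $\cS_+$, its shapes form a set of dimension $4-d$, and $V$ contains their fibers $F_q$.

\smallskip\noindent
{\it Step 1: a vanishing mass.}
The nonnegative masses in $F_q$ form a polytope of dimension $d$. Its boundary points with at least two positive masses form a set of dimension $d-1$. As $q$ varies, we obtain a three-dimensional semialgebraic subset of $V$. Its projection to the masses has finite fibers, by (R2) and the remark after Lemma \ref{lem:test}. After relabelling, it contains a connected Nash threefold on which $m_5=0$ and $(m_1,\dots,m_4)$ ranges over an open set of positive masses. Let $Y\subset V$ be its Zariski closure.

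On this threefold, the first four bodies form a noncollinear central configuration. Their stress matrix has rank one, which gives Dziobek's relations
\begin{equation}\label{eq:dziobek}
t_{ij}=\xi_i\xi_j\qquad(i<j\leq4).
\end{equation}
Here $(m_i\xi_i)$ is a nonzero complex multiple of the affine dependency of the four points. No $\xi_i$ is zero, since otherwise three collinear points would be equidistant from $q_i$.

We claim that $\lambda$ is not constant on $F_q$. Otherwise take positive masses $m'$ in $F_q$ with the same $\lambda$. Put $\alpha=\sum_{j\leq4}m'_j\xi_j$ and $\beta=\sum_{j\leq4}m'_j\xi_jq_j$. For $i\leq4$, equation \eqref{eq:cc} reads
$$
\xi_i(\alpha q_i-\beta)+m'_5t_{i5}(q_i-q_5)=0.
$$
So $\alpha q_5-\beta$ is parallel to every $q_i-q_5$, and hence is zero. Therefore $t_{i5}=\xi_i\xi_5$ with $\xi_5=-\alpha/m'_5$, and $\sum_{j\leq5}m'_j\xi_j=0$. The stress matrix for $m'$ is then $(m'_i\xi_im'_j\xi_j)$, which has rank one. This contradicts (R3).

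By the claim and Lemma \ref{lem:equations}, the equations $W_l=0$ hold on $Y$ for {\it every} value of $\lambda$.

\smallskip\noindent
{\it Step 2: a second vanishing mass.}
We work at the generic point of $Y$, and rescale so that $\lambda=1$, $q_1=(0,0)$ and $q_2=(r_{12},0)$. Note that $|r_{14}|,|r_{24}|,|r_{34}|$ cannot all be less than one if the triangle $q_1q_2q_3$ is bounded with unit sides. Indeed, $z_4$ is close to at most one $z_a$, and $w_4$ to at most one $w_a$.

The field $\C(\xi_1,\dots,\xi_4)$ has transcendence degree three, because the masses are algebraic over it. If $\xi_4$ were transcendental over $\C(\xi_1,\xi_2,\xi_3)$, a valuation trivial on that field with $|\xi_4|>1$ would contradict the preceding remark. Thus $\xi_1,\xi_2,\xi_3$ are algebraically independent, and so are $r_{12},r_{13},r_{23}$.

Take the valuation given by the order of vanishing at $r_{12}=r_{13}=r_{23}=1$. By \eqref{eq:dziobek},
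$$
(t_{14}:t_{24}:t_{34})=(t_{23}^{-1}:t_{13}^{-1}:t_{12}^{-1}).
$$
So the $t_{a4}$ have a common absolute value, and their two ratios have algebraically independent residues. The common value is at most one, by the remark above. If $q_4$ were unbounded, two of the $\bar t_{a4}$ would equal $-1$, contrary to this independence. By Lemma \ref{lem:lagrange}(1), the $t_{a4}$ are therefore units. It follows that $\bar q_4$ is a generic point of $\mathcal Z$.

In particular, the entries of the affine dependency have equal absolute values. Since $|\xi_4|>|\xi_a|$, we obtain $\bar m_4=0$. The remaining masses $(\bar m_1:\bar m_2:\bar m_3)=\mu(\bar q_4)$ are generic.

\smallskip\noindent
{\it Step 3: the limit point.}
Apply Lemma \ref{lem:test} to $q_5$, with the origin at the center of mass. Its hypotheses hold by Lemma \ref{lem:lagrange}(3) and the genericity of the masses. Thus $q_5$ is bounded, and $r_{15},r_{25},r_{35}$ are units. By Step 1 we may use Lemma \ref{lem:pair} with $\lambda=0$, so $r_{45}$ is a unit too.

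The residue is therefore a point $p\in V$. It consists of an equilateral triangle with generic masses and two massless bodies. Consider a tangent vector of $\cS$ at $p$ with $dm=0$, in the normalization $r_{12}=1$. The first three equations \eqref{eq:cc} give $dt_{12}=dt_{13}=dt_{23}=0$. Hence $\lambda$ and the triangle are stationary. By Lemma \ref{lem:lagrange}(2), so are $q_4$ and $q_5$. Thus $\dim T_p\cS\leq4$, contrary to \eqref{eq:tangent}.
\end{proof}

\begin{corollary}\label{cor:rank}
At the generic point of $V$, the Jacobian of $W_1,\dots,W_5,\Pi$ on $\cX\times\mathbb{A}^1$ has rank at most two.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:masses}, the tangent space of $\cS$ injects into the seven-dimensional tangent space of $\cX\times\mathbb{A}^1$. Now use \eqref{eq:tangent} and Lemma \ref{lem:equations}.
\end{proof}

\subsection{Dominance}

\begin{proposition}\label{prop:dominant}
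After relabelling, $V$ dominates the shape space of the bodies $1,2,3,4$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:masses}, the shapes in $\Sigma$ form a four-dimensional set. With $q_1,q_2$ fixed, the other three bodies cannot all be confined to curves. So we may assume that the triangle $q_1q_2q_3$ ranges over an open set.

Suppose that the shapes of $(q_1,q_2,q_3,q_4)$ and of $(q_1,q_2,q_3,q_5)$ both form sets of dimension at most three. Fix a general triangle. Its fiber in $\Sigma$ is a surface, while $q_4$ and $q_5$ are confined to real curves. The fiber therefore contains a product of two arcs.

On the Zariski closure of this product, $z_4$ and $z_5$ are algebraically independent. For $i=4,5$, the function $w_i$ is nonconstant and algebraic over $\C(z_i)$. Take the valuation given by the order of vanishing along $z_4=z_5$. It is trivial on the function field of each arc. The hypotheses of Lemma \ref{lem:pair} hold with $p_i=q_i$, because the triangle is scalene and no four bodies are collinear. But $|r_{45}|<1$, which is a contradiction.
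\end{proof}

\section{Flattening four bodies}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
At the generic point of $V$, write $q_i=(x_i,\delta y_i)$ and $p_i=(x_i,y_i)$, with
$$
p_1=(0,0),\qquad p_2=(1,0),\qquad y_3=1.
$$
By Proposition \ref{prop:dominant}, $x_3,x_4,y_4,\delta$ form a transcendence basis of $\C(V)$. Extend the $\delta$-adic valuation to $\C(V)$.

The residues of $q_1,\dots,q_4$ are four generic points of a line, as in \S\ref{sec:line}. We omit the bars on their coordinates and distances. After adjoining $k$, the residue field is algebraic over $k(y_4)$, and $y_4$ is transcendental over $k$. From now on the determinants $\Delta$ are formed from the $p_i$, which divides each $W_l$ by $\delta^2$. We distinguish four cases according to $p_5$.

\medskip\noindent
\underline{Case 1: $p_5$ is bounded and $\bar x_5=x_i$ for some $i\leq4$.}
We may assume $i=4$. Then $|r_{45}|<1$, contrary to Lemma \ref{lem:pair}.

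\medskip\noindent
\underline{Case 2: $p_5$ is bounded and $\bar x_5\neq x_1,\dots,x_4$.}
The residues satisfy the hypotheses of Proposition \ref{prop:collinear}. Hence $\lambda$ is bounded, and a $3\times3$ minor of the Jacobian with respect to $(\lambda,y_4,y_5)$ has nonzero residue. This contradicts Corollary \ref{cor:rank}.

\medskip\noindent
\underline{Case 3: $|x_5|>1$ and $|y_5|\leq|x_5|$.}
Put $\rho=(x_5^2+\delta^2y_5^2)^{-3/2}$, so that $|\rho|<1$. There are signs $\varepsilon_i$ such that
\begin{equation}\label{eq:far}
\rho_{i5}=\varepsilon_i\rho\,(1+3x_i/x_5+\eta_i),\qquad|\eta_i|<|x_5|^{-1}.
\end{equation}
If $|\lambda|>|\rho|$, then $\Pi/\lambda^2$ has residue $R\neq0$, by \eqref{eq:ones} and the degree bound in Lemma \ref{lem:equations}. Hence $|\lambda|\leq|\rho|$ and $\bar\lambda=0$.

Let $f\in\PP^3$ be the residue of $(t_{15}:\dots:t_{45})$. By \eqref{eq:far}, it lies on the line joining $(1)_i$ to $(\varepsilon_i)_i$ if the signs are not all equal. Otherwise it lies on the line joining $(1)_i$ to $(x_i)_i$. We have $\Pi_0(f)=0$, while $\Pi_0(1,1,1,1)=R\neq0$. So $f$ is defined over $k$.

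Let $\alpha$ be the residue of $y_5/x_5$, and put $u_i=y_i-\alpha x_i$ for $i\leq4$. Regard $u$ as a point of the projective plane of vectors modulo constants. It is not defined over $k$, because $y_4$ is transcendental. The residue of $W_5/x_5^2$ gives
$$
\cyc\rho_{bc}\rho_{a4}\,u_{bc}u_{a4}=0.
$$
This conic is smooth, since the three products $\rho_{bc}\rho_{a4}$ are distinct. So $u$ is its generic point. The conic does not pass through the point $x$, since $P(0)\neq0$.

The residue of $W_4/x_5$ gives
$$
\cyc\rho_{bc}f_a\,(x_{b4}u_{c4}-x_{c4}u_{b4})\,u_{a4}=0.
$$
This quadratic form in $u$ has coefficients in $k$. It vanishes on the conic and at $x$, so it is zero. Hence $\rho_{bc}f_a$ is independent of $a$. The same argument applies to $W_1,W_2,W_3$. This contradicts Lemma \ref{lem:generic}(3).

\medskip\noindent
\underline{Case 4: $|y_5|>\max(1,|x_5|)$.}
The coefficients of $W_5/y_5^2$, as a polynomial in $\lambda$, reduce to those of $P$. So $\lambda$ is bounded and $\bar\lambda=\lambda_0$. The vector $(t_{15},\dots,t_{45})$ is nonzero, since otherwise the first four bodies would be cocircular throughout $\Sigma$. Let $f\in\PP^3$ be its residue. Then $Q(f)=0$, and $W_4=0$ gives
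\begin{equation}\label{eq:linear}
\cyc t_{bc}f_a\,x_{a4}\Delta_{bc4}=0.
\end{equation}
There are three analogous equations from $W_1,W_2,W_3$. All four have degree at most one in $y_4$.

The only linear relation over $k$ among the three functions $x_{a4}\Delta_{bc4}$ of $y_4$ is that their sum is zero. So \eqref{eq:linear} holds identically in $y_4$ only if $t_{bc}f_a$ is independent of $a$. By Lemma \ref{lem:generic}(3), one of the four equations is not an identity. Say it comes from $W_l$. Its coefficient of $y_4$ is then nonzero. In particular, $f$ is not defined over $k$.

We now locate $q_5$. If $|\rho_{i5}|>1$, then $z_5$ or $w_5$ has residue $x_i$. This happens for at most two indices $i$. If it happens at all, $f$ is supported on these indices. Since $Q(f)=0$ and all coefficients in \eqref{eq:Q} are nonzero, $f$ would be a coordinate point. This is excluded, so all $\rho_{i5}$ are bounded.

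If $q_5$ were unbounded, at least three of the $\bar t_{i5}$ would equal $-\lambda_0\neq0$. By \eqref{eq:sum}, the equation $Q=0$ would determine the fourth as an element of $k$. This is also excluded. So $q_5$ is bounded and all $r_{i5}$ are units.

By Lemma \ref{lem:generic}(4), the vector $(\bar t_{i5})$ is nonzero, so it represents $f$. Thus $\bar q_5$ is a zero of $Q$ that is not defined over $k$. Write $q_5=(x_5,h)$. Proposition \ref{prop:curve} gives $\bar h\neq0$ and $dQ\neq0$ at $\bar q_5$.

Use $(x_3,x_4,y_4,\delta,x_5,h,\lambda)$ as coordinates. The functions $\delta^2W_5$, $\Pi$ and $\delta W_l$ are regular at $\delta=0$. There, the first is $h^2P(\lambda)$ and the second is independent of $y_4$. The third is $\pm h$ times the left side of \eqref{eq:linear} for the index $l$, with $f_i=t_{i5}$. Differentiate them with respect to $\lambda$, a suitable coordinate of $q_5$, and $y_4$. The residue of the resulting matrix is triangular, with nonzero diagonal entries. This contradicts Corollary \ref{cor:rank}.

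\medskip
The four cases are exhaustive. Hence $\Sigma$ does not exist.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
We recall Palmore's count. The function $U\sqrt I$ is proper and bounded below on the shape space, whose Poincar\'e polynomial is
$$
(1+2s)(1+3s)(1+4s)=1+9s+26s^2+24s^3.
$$
We may assume that there are finitely many critical points. By Theorem \ref{thm:main}, the Morse polynomial exceeds the Poincar\'e polynomial by $(1+s)E(s)$, where $E$ has nonnegative coefficients. By (R1), there are at least $60$ critical points of index three, so $E(1)\geq60-24=36$. The total number is at least $60+2\cdot36=132$.
\end{proof}

\end{document}
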